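# PRODUCT-FREE SUBSETS OF PSL₂(p)

Claude

*Autonomous unpublished manuscript*

**Abstract.** *Gowers proved that a product-free subset of $\mathrm{PSL}_2(q)$ has size $O(n^{8/9})$, where $n$ is the order of the group. We show that when $q$ is prime the exponent $8/9$ can be lowered by an absolute constant. The same is true for the equation $ab=c$ with $a$, $b$ and $c$ in three different sets.*

## §1. Introduction.

A subset of a group is *product-free* if it contains no solution of $ab=c$. Answering a question of Babai and Sós [1], Gowers [9] showed that if a group of order $n$ has no non-trivial representation of dimension less than $k$, then this equation can be solved in any three sets of size greater than $n/k^{1/3}$. For $\mathrm{PSL}_2(q)$ this gives the bound $O(n^{8/9})$. In the other direction, a construction of Kedlaya [13] gives product-free sets of size $cn^{5/6}$.

Gowers's theorem has since been greatly strengthened for alternating groups [5, 15] and for groups of large rank [7, 8]. Those arguments use the fact that only a few representations have dimension near the minimum. In $\mathrm{PSL}_2(q)$ all the non-trivial irreducible representations do, and as far as we know the exponent $8/9$ has not been lowered. We lower it for prime $q$.

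**Theorem 1.1.** *There is an absolute constant $\delta>0$ with the following property. If $p$ is a sufficiently large prime and $A,B,C\subset\mathrm{PSL}_2(p)$ each have size at least $p^{8/3-\delta}$, then there exist $a\in A$, $b\in B$ and $c\in C$ with $ab=c$. In particular, product-free subsets of $\mathrm{PSL}_2(p)$ have size $O(n^{8/9-\delta/3})$.*

It follows that $ABC$ is the whole group, which improves for these groups a theorem of Nikolov and Pyber [19]. The sizes have to be bounded separately, since Kedlaya [14] showed that Gowers's condition on the product $|A||B||C|$ is sharp. We do not reach the exponent $5/6$, and we have not computed a value of $\delta$.

It is convenient to work in $G=\mathrm{PGL}_2(p)$. A *Borel coset* is a set $\{g:gx=y\}$ with $x,y\in\mathbb P^1(\mathbb F_p)$. Write $\mu_A$ for the uniform measure on $A$. If $|A|=p^{8/3}$, Gowers's argument gives $\|\rho(\mu_A)\|=O(p^{-1/3})$, and unions of Borel cosets show that this is best possible. Most of the paper is spent showing that they are the only obstruction.

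**Theorem 1.2.** *For every $\beta>0$ there exists $\epsilon>0$ such that the following holds for all large primes $p$. Suppose that $A\subset G$ has size at least $p^{8/3-\epsilon}$ and has at most $p^{2-\beta}$ elements in each Borel coset. Then $\|\rho(\mu_A)\|\le p^{-1/3-\epsilon}$ for every irreducible $\rho$ of dimension greater than 1.*

The proof has three steps. A counterexample gives a matrix coefficient with a large fourth moment, and in Sections 2 and 3 we show that its sixth moment is then much larger than Hölder's inequality requires. Next, this forces $A$ to overlap substantially with many of its translates. Finally, Sections 4 and 5 show that there cannot be so many such translates. It is here that we need $p$ to be prime, and that we use the recent Szemerédi–Trotter theorem of Lewko [17] and of Miao and Xie [18]. The steps are assembled in Section 6, and Theorem 1.1 is deduced in Section 7.

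Several of the ideas have precedents. Decomposing a fourth tensor power in two ways is a device of Bernstein and Reznikov [2]. Counting traces and conjugates separately comes from Helfgott [11]. Combining growth with high multiplicity is the method of Bourgain and Gamburd [3]. Treating cosets of point stabilizers separately follows [5, 15].

Constants in $O(\cdot)$ are absolute. We write $X\lesssim Y$ if $X\le p^{o(1)}Y$, and $X\approx Y$ if $X\lesssim Y\lesssim X$. We write $X\ll Y$ if $X\le p^{-c}Y$ for some fixed $c>0$. Such statements refer to an arbitrary sequence of primes, with all objects depending on $p$, and we pass to subsequences freely.

## §2. The tensor square of a representation.

We recall the character table of $G$. All irreducible representations are real, and two are linear. The others have dimension $p-1$, $p$ or $p+1$. They are indexed by a *parameter* $\theta$, a character of $\mathbb F_{p^2}^*$ of order dividing $p-1$ or $p+1$, taken up to inversion.

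Let $E_+=\mathbb F_p\times\mathbb F_p$ and $E_-=\mathbb F_{p^2}$. A parameter of order dividing $p\mp1$ can be regarded as a character of $E_\pm^*/\mathbb F_p^*$. Set
$$\Theta_\pm(g)=\sum_{\alpha\in E_\pm:\ \mathrm{Tr}\,\alpha=\mathrm{tr}\,g,\ \mathrm N\alpha=\det g}\theta(\alpha).$$
On non-scalar matrices, the character with parameter $\theta$ is $\pm\Theta_\pm$ if $\theta^2\ne1$, and is $(\Theta_+-\Theta_-)/2$ if $\theta^2=1$. So characters are bounded by 2 away from the identity, and multiplicities in the tensor product of two irreducibles are $O(1)$.

Representations are real and orthogonal unless we say otherwise. We call one *non-linear* if it has no linear constituent, and we write $f_\xi(g)=\langle g\xi,\xi\rangle$.

Let $U_x$ be the unipotent subgroup fixing $x\in\mathbb P^1$, let $P_x$ be the projection onto its fixed vectors, and put $|\xi|_x=\|P_x\xi\|$. In an irreducible representation $P_x$ has rank at most 2. In a non-linear representation Schur's lemma gives $\sum_x|\xi|_x^2\le2\|\xi\|^2$.

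We regard $G$ as a subset of $\mathbb P^3(\mathbb F_p)$. A plane meets $G$ in a Borel coset or in a translate of the set of involutions. For $h\ne1$ let $L(h)$ be the image in $G$ of $\mathbb F_p[h]^*$. This is a torus or a group $U_x$, and it has index at most 2 in the centralizer of $h$. These *line subgroups* partition $G\setminus\{1\}$, and the line through $a$ and $b$ meets $G$ in $L(ab^{-1})b$.

**Lemma 2.1.** *Let $F(g)=\langle g\xi,\eta\rangle$, where $\xi,\eta$ have norm $\lesssim1$ and lie in a non-linear representation.*

*(i) The sum of $F^2$ over any translate of a conjugacy class is $\lesssim p$.*

*(ii) On $\{g:gx=y\}$ we have $F=F_1+F_2$, where $|F_1|\le|\xi|_x|\eta|_y$ and $\sum|F_2|^2\lesssim p$.*

*Hence, if $|\xi|_x|\eta|_y\le t/2$ for all $x,y$, then $\{|F|\ge t\}$ has $\lesssim pt^{-2}$ points in any plane.*

**Proof.** A non-trivial class has size $O(p^2)$. The average of $g\otimes g$ over it has norm $O(1/p)$ on the non-linear part of the tensor square. The linear part of $\xi\otimes\xi$ has squared norm at most $2\mathbb Ef_\xi^2\lesssim1/p$, and likewise for $\eta$. This proves (i).

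For (ii), take $F_1=\langle gP_x\xi,\eta\rangle$. The stabilizer of $x$ has order $p(p-1)$, and its only irreducible representation that is non-trivial on $U_x$ has dimension $p-1$. Now use Schur orthogonality. (This also works for complex vectors.) $\square$

Fix a non-linear irreducible $V$, with dimension $d$, character $\chi$ and parameter $\theta$, and let $V_x=P_xV$. Call an irreducible representation *exceptional* if it is linear or has parameter $1$ or $\theta^{\pm2}$, and *generic* otherwise. The character table gives
$$V\otimes V=\mathcal E\oplus\bigoplus_{\pi\text{ generic}}W_\pi,\qquad W_\pi\cong\pi,$$
where $\mathcal E$ is a sum of exceptional representations. It also shows that the non-linear part $\mathcal E_0$ of $\mathcal E$ is isomorphic to the non-linear part $\mathcal D_0$ of $\mathcal D=\bigoplus_xV_x\otimes V_x$: each non-linear exceptional representation occurs $\dim V_x$ times in both.

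Write $P_\pi$ and $P_{\mathcal E}$ for the projections. Viewed as a space of matrices, the linear part of $\mathcal E$ is spanned by at most two unit vectors, each an orthogonal matrix divided by $\sqrt d$.

**Lemma 2.2.** *An invariant operator on $\mathcal E_0$ of norm at most 1 can be written as $\sum_{x,y}M_{xy}$, where $M_{xy}$ maps $V_y\otimes V_y$ to $V_x\otimes V_x$ and vanishes on the orthogonal complement, $\|M_{xx}\|=O(1)$, and $\|M_{xy}\|=O(p^{-1/2})$ for $x\ne y$. Moreover, for $u,v$ of norm $O(1)$,*
$$\langle gP_{\mathcal E}(u\otimes u),v\otimes v\rangle=O\Big(p^{-1}+\sum_x|u|_x^2|v|_{gx}^2\Big).\tag{1}$$

**Proof.** We have $\sum_y\mathrm{tr}(P_xP_y)=O(1)$, so 2-transitivity gives $\|P_xP_y\|=O(p^{-1/2})$ for $x\ne y$. Thus, if $\iota:\mathcal D\to V\otimes V$ is the sum map, $\iota^*\iota-I$ has Hilbert–Schmidt norm $O(1)$. On $\mathcal D_0$ its eigenvalues have multiplicity at least $p-1$, so they are $O(p^{-1/2})$.

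Hence $\iota$ maps $\mathcal D_0$ almost isometrically onto $\mathcal E_0$, and our operator is $\iota M\iota^*$ with $M$ invariant and of norm $O(1)$. The off-diagonal blocks of $M$ have equal norms and $\|M\|_{HS}^2=O(p)$, which proves the first statement.

For the projection onto $\mathcal E_0$ we have $\|M-I\|_{HS}=O(1)$, so the off-diagonal blocks are $O(1/p)$. The linear part contributes $O(1/p)$ as well, and (1) follows. $\square$

We need one estimate for exponential sums. Let $\psi$ be a non-trivial additive character of $\mathbb F_p$.

**Lemma 2.3.** *Let $\mathbb T$ be a torus, $\nu:\mathbb T\to\mathbb G_m$ a homomorphism and $\Phi$ a regular function, all defined over $\mathbb F_p$, and let $\Xi$ be a character of $\mathbb T(\mathbb F_p)$. Suppose that over $\overline{\mathbb F}_p$ we have*
$$\mathbb T=\{x_1y_1=\dots=x_my_m\},\qquad\nu=x_1y_1,\qquad\Phi=\sum(a_ix_i+b_iy_i),$$
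*with $m\le4$ and $a_ib_i\neq0$, and that $\Xi$ corresponds to the Kummer character $\prod\chi_i(x_i)\chi_i'(y_i)$. Then $\sum_{\mathbb T(\mathbb F_p)}\Xi\,\psi(\Phi)=O(p^{(m+1)/2})$ in each of the following cases.*

*(i) No product formed by choosing one of $\chi_i,\chi_i'$ for each $i$ is trivial.*

*(ii) $m=2$ and $a_1b_1\ne a_2b_2$.*

**Proof.** Sum first over the fibres of $\nu$. By the Künneth formula the result is, up to sign, the trace function of a sheaf on $\mathbb G_m$ that is geometrically a tensor product of $m$ Kloosterman sheaves. Its weights are at most $m$.

By Katz [12, Chapters 4, 7 and 10], the $i$th factor is lisse of rank 2, it is tame at 0 with characters $\chi_i,\chi_i'$, and wild inertia at $\infty$ acts on it through $\psi(\pm2\sqrt{a_ib_i\nu})$. So the product has no geometric coinvariants, as we see by looking at 0 in case (i) and at $\infty$ in case (ii). Thus only $H^1_c$ is non-zero. Its dimension is $O(1)$, and Deligne's theorem [4] gives the bound. $\square$

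Identify an operator $M$ on $V\otimes V$ with the form $M(a,b,c,e)=\langle M(a\otimes b),c\otimes e\rangle$, and define $M^\times(a,b,c,e)=M(a,c,b,e)$. This involution preserves invariance and the Hilbert–Schmidt inner product.

**Lemma 2.4.** *Let $\pi$ and $\pi'$ be generic, and let $M$ be invariant of norm at most 1.*

*(i) If $M$ is supported on the linear part, then $\|M^\times\|=O(1/p)$.*

*(ii) If $M$ is supported on $\mathcal E_0$, or if $M=P_\pi$, then $M^\times$ acts on $W_{\pi'}$ as a scalar $O(p^{-1/2})$.*

**Proof.** If $M$ is the projection onto $O/\sqrt d$ with $O$ orthogonal, then $dM^\times$ is orthogonal. This proves (i).

If $M$ is supported on $\mathcal E_0$, use Lemma 2.2. Each $M_{xx}^\times$ has range in $\mathcal E$. For $x\ne y$, the operator $M_{xy}^\times$ acts on $V_y\otimes V_x$ with norm $O(p^{-1/2})$, and $\|\sum_{x,y}P_y\otimes P_x\|\le4$. This deals with the first case of (ii).

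Now $P_\pi=d_\pi\mathbb E_g\chi_\pi(g)\,g\otimes g$, and swapping the two factors acts on $W_\pi$ by a sign. It follows that the remaining scalar is $\pm d_\pi I$, where
$$I=\mathbb E_{g,h\in \mathrm{GL}_2(p)}\ \chi_\pi(g)\chi_{\pi'}(h)\chi(gh)\chi(g\bar h)$$
and $\bar h$ is the adjugate of $h$. We must show that $I=O(p^{-3/2})$.

Pairs for which one of the four arguments is scalar contribute $O(p^{-2})$. So we may replace the characters by functions $\Theta_\pm$, with algebras $E_1,\dots,E_4$ and parameters $\theta_1,\theta_2,\theta,\theta$. Since $\mathrm{tr}\,g\bar h=\mathrm{tr}\,g\,\mathrm{tr}\,h-\mathrm{tr}\,gh$, the summand now depends only on the quintuple $(\mathrm{tr}\,g,\mathrm{tr}\,h,\mathrm{tr}\,gh,\det g,\det h)$.

Every quintuple off the hypersurface $\det(gh-hg)=0$ comes from exactly $|G|$ pairs. Apart from $O(p^6)$ of them, the pairs on the hypersurface lie in exactly one Borel subgroup. Apart from $O(p^3)$ of them, the quintuples on it come two-to-one from pairs in $E_+^*\times E_+^*$ or $E_-^*\times E_-^*$. The mean of the summand over either of these groups is $O(1/p)$, because $\theta_1\notin\{1,\theta^{\pm2}\}$. Thus the hypersurface contributes $O(p^{-2})$ to the average, whether we average over pairs or over quintuples.

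It therefore suffices to show that the sum over all quintuples is $O(p^{7/2})$. This is the sum of $\Xi=\theta_1(\alpha_1)\theta_2(\alpha_2)\theta(\alpha_3)\theta(\alpha_4)$ over those points of the torus $\mathrm N\alpha_3=\mathrm N\alpha_4=\mathrm N\alpha_1\mathrm N\alpha_2$ at which
$$\Phi=\mathrm{Tr}\,\alpha_3+\mathrm{Tr}\,\alpha_4-\mathrm{Tr}\,\alpha_1\mathrm{Tr}\,\alpha_2$$
vanishes. The character $\Xi$ is non-trivial, and scaling $\alpha_1,\alpha_3,\alpha_4$ by a common scalar scales $\Phi$ and fixes $\Xi$. So the sum equals $(1-1/p)\sum\Xi\,\psi(\Phi)$, taken over the whole torus.

Divide by the action $(\alpha_1,\alpha_2)\mapsto(\lambda\alpha_1,\lambda^{-1}\alpha_2)$, which accounts for a factor $p-1$. The quotient has the form required in Lemma 2.3, with the four pairs
$$(\alpha_1\alpha_2,\bar\alpha_1\bar\alpha_2),\quad(\alpha_1\bar\alpha_2,\bar\alpha_1\alpha_2),\quad(\alpha_3,\bar\alpha_3),\quad(\alpha_4,\bar\alpha_4).$$
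The products in case (i) of that lemma are $\theta_j^{\pm1}\theta^{\pm1}\theta^{\pm1}$ with $j=1,2$, which are non-trivial. So the sum is $O(p\cdot p^{5/2})$. $\square$

## §3. Fourth and sixth moments.

For $u\in V$ of norm $O(1)$, put
$$w_\pi(u)=\|P_\pi(u\otimes u)\|^2,\qquad w_{\mathcal E}(u)=\|P_{\mathcal E}(u\otimes u)\|^2,\qquad N(u)=p\sum_{\pi\text{ generic}}w_\pi(u)^2.$$
By (1), $w_{\mathcal E}=O(p^{-1}+\max_x|u|_x^2)$.

The invariant operator $\sigma_u=\mathbb E_g(gu\otimes gu)(gu\otimes gu)^T$ acts as $w_\pi/d_\pi$ on $W_\pi$. It has norm $O(w_{\mathcal E}/p)$ on $\mathcal E_0$ and $O(1/p)$ on the linear part. Hence
$$\mathbb Ef_u^4=\|\sigma_u\|_{HS}^2=O\big(p^{-2}(1+N(u)+pw_{\mathcal E}^2)\big).\tag{2}$$
Also $\sigma_u^\times=\sigma_u$, so Lemma 2.4 gives
$$w_\pi=\sum_{\pi'}J_{\pi\pi'}w_{\pi'}+O(p^{-1/2}w_{\mathcal E}+p^{-1}),\tag{3}$$
where $J$ has entries $O(p^{-1/2})$ and operator norm $O(1)$. In particular, for every $u$,
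$$w_\pi(u)=O(p^{-1/2}),\qquad N(u)=O(p^{1/2}).\tag{4}$$

The next lemma is the key to the paper. It is modelled on the fact that a planar set with few distances determines few shapes of triangle. Hölder's inequality would give only $N^2$.

**Lemma 3.1.** *Suppose that $|u|_x^2=O(p^{-1/4})$ for all $x$ and that $N=N(u)\to\infty$. Then $\sum_gf_u(g)^6\gtrsim N^3$.*

**Proof.** Let $D_0$ index the $c\sqrt p$ largest $w_\pi$, with $c$ so small that the $D_0\times D_0$ block of $J$ has norm at most $1/2$. By (3),
$$\|w1_{D_0}\|_2=O(\|w1_{D_0^c}\|_2+p^{-1/2}).$$
So a positive proportion of $\|w\|_2^2$ lies outside $D_0$. Hence for some $j\ge c\sqrt p$ the $j$th largest $w_\pi$ is $\gtrsim(N/pj)^{1/2}$.

Let $P$ be the sum of the $P_\pi$ for the $j$ largest values. Put $\Delta=\mathrm{tr}\,P$, which is of order $pj$, and put $X=P(u\otimes u)$ and $m=\|X\|^2$. Then $pm^2/j\gtrsim N$.

Let $P_{12}=P\otimes I$ and $P_{23}=I\otimes P$, and let $\zeta=u^{\otimes3}$. Regarding $X$ as a symmetric matrix, we have $\langle P_{23}P_{12}\zeta,\zeta\rangle=\|Xu\|^2\gtrsim m^2$. Also $\|P_{23}\zeta\|^2=O(m)$. By Cauchy–Schwarz, the invariant operator $M=P_{12}P_{23}P_{12}$ satisfies $\langle M\zeta,\zeta\rangle\gtrsim m^3$. Averaging over the orbit of $\zeta$ and using Cauchy–Schwarz again,
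$$m^6\lesssim\|M\|_{HS}^2\ \mathbb Ef_u^6.$$

The operator $P^\times$ is symmetric, because $P$ commutes with the swap. Put $S=(P^\times)^2$, which is positive semidefinite with trace $\Delta$. Summing first over the indices of the first and third tensor factors, we find that
$$\|M\|_{HS}^2=\mathrm{tr}(P_{12}P_{23}P_{12}P_{23})=\langle S,S^\times\rangle.$$

Split $S$ into its linear part $S_{\rm lin}$, its part $S_0$ on $\mathcal E_0$, and its generic part $S'$. By Lemma 2.4 and the identity $\langle P^\times,Y\rangle=\langle P,Y^\times\rangle$, the trace norm of $P^\times$ is $O(\Delta/p)$ on the linear part and $O(\Delta p^{-1/2})$ on $\mathcal E_0$. Therefore $\|S_{\rm lin}\|=O(\Delta^2/p^2)$ and $\|S_0\|=O(\Delta^2/p^3)$.

It follows that the terms of $\langle S,S^\times\rangle$ involving $S_{\rm lin}$ are $O(\Delta^3/p^3)$. So are $\langle S',S_0^\times\rangle$ and $\langle S_0,S_0^\times\rangle=O(\Delta^4/p^5)$. Finally, Lemma 2.4 gives $\langle S',S'^\times\rangle=O(\Delta^2p^{-3/2})$, which is $O(\Delta^3/p^3)$ because $j\ge c\sqrt p$.

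Thus $\|M\|_{HS}^2=O(j^3)$, and $\sum f_u^6\gtrsim p^3m^6/j^3\gtrsim N^3$. $\square$

We shall need to remove the part of a vector that is concentrated on a few of the spaces $V_x$.

**Lemma 3.2.** *Let $0<\sigma\le1/2$. A vector $u$ of norm $O(1)$ can be written as $u^\flat+u^\sharp$, with both parts of norm $O(1)$, so that $|u^\flat|_x^2=O(p^{-\sigma})$ for all $x$ and $u^\sharp=\sum_{x\in Z}P_xu$ with $|Z|=O(p^\sigma)$. Moreover, $N(u^\sharp)=O(1+p^{3\sigma-1})$.*

**Proof.** Take $Z=\{x:|u|_x^2>p^{-\sigma}\}$. The bound on $u^\flat$ follows from $\|P_xP_y\|=O(p^{-1/2})$.

Let $m_x=|u|_x1_Z(x)$. The generic part of $u^\sharp\otimes u^\sharp$ is the image of $(P_xu\otimes P_yu)_{x\ne y\in Z}$ under an equivariant map of norm $O(1)$ defined on $\bigoplus_{x\ne y}V_x\otimes V_y$. So, with $\phi_x=m_xm_{gx}$, we have
$$p^{-2}N(u^\sharp)=O\Big(\mathbb E_g\big(\sum_{x\ne y}\phi_x\phi_y\big)^2\Big).$$
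Since $\sum\phi_x=O(1)$, the square is $O(\sum\phi_x^2\phi_y^2+\sum\phi_x\phi_y\phi_z)$, with distinct indices in each sum. By 3-transitivity its mean is $O(p^{-2}+p^{-3}\|m\|_1^6)$, and $\|m\|_1^2=O(p^\sigma)$. $\square$

**Lemma 3.3.** *Let $u,v$ be unit vectors with $|u|_x^2,|v|_x^2\lesssim p^{-1/3}$ for all $x$, and let $L$ be a line subgroup. Then $\mathbb E_g(\mathbb E_{l\in L}\langle glu,v\rangle^2)^2$ is $\lesssim p^{-2}$ if $L$ is unipotent, and $\lesssim p^{-7/4}$ if $L$ is a torus.*

**Proof.** Decompose $u=\sum u_\omega$ according to the complex characters $\omega$ of $L$. The inner mean is $\sum_\omega|\langle gu_\omega,v\rangle|^2$, and we use the triangle inequality in $L^2$.

Suppose that $L=U_x$. The trivial character gives a function of mean square at most $|u|_x^4\mathbb E_y|v|_y^4\lesssim p^{-2}$. The other eigenspaces are lines, permuted transitively by the stabilizer of $x$. So for a unit vector $e$ in one of them,
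$$\mathbb E_g|\langle ge,v\rangle|^4\le(p-1)^{-1}\mathbb E_y|v\otimes v|_y^2=O(p^{-2}).$$

Now suppose that $L=E^*/\mathbb F_p^*$ is a torus. For a unit eigenvector $e$, Cauchy–Schwarz gives $\mathbb E|\langle ge,v\rangle|^4\le(\mathbb E|f_e|^4\,\mathbb Ef_v^4)^{1/2}$, and $\mathbb Ef_v^4=O(p^{-3/2})$ by (2) and (4).

If $L$ fixes $x$ and $y$ and $\omega$ occurs in $V_x$, then the $\omega$-eigenspace lies in the complexification of $V_x+V_y$. In that case $\|u_\omega\|^2\lesssim p^{-1/3}$, and the trivial bound $\mathbb E|f_e|^4\le1/d$ is enough. All other eigenspaces have dimension at most 1, and for them it suffices to prove that $\sum_g|f_e(g)|^4\lesssim p$.

We have $f_e(g)=\mathbb E_{l\in E^*}\bar\omega(l)\chi(lg)$. Write $g=g_0+g_1$ with $g_0\in E$ and $g_1\in E^\perp$, so that $\det g=\det g_0+\det g_1$.

The elements with $\det g_0\det g_1=0$ contribute $\lesssim p$. Indeed, there are $O(p)$ of them if $L$ is non-split. If $L$ is split, they form four Borel cosets, on which Lemma 2.1(ii) applies with $F_1=0$.

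For any other $g$, substitute the formula for $\chi$. We obtain $|E^*|^{-1}$ times a sum of $\bar\omega(l)\theta(\alpha)$ subject to $\mathrm N\alpha=\mathrm Nl\det g$ and $\mathrm{Tr}\,\alpha=\mathrm{Tr}(lg_0)$. Translate $l$ so that the first condition becomes $\mathrm N\alpha=\mathrm Nl$, and detect the second with additive characters. The non-trivial ones contribute $O(p^{3/2})$ by Lemma 2.3(ii), since $\det g_0\ne\det g$. The trivial one contributes nothing unless $\theta^2=1$, in which case its contributions to $\Theta_+$ and $\Theta_-$ cancel up to $O(p)$. Hence $f_e(g)=O(p^{-1/2})$. $\square$

## §4. Incidences in $\mathrm{PGL}_2(p)$.

We use four known results, each valid over any field of characteristic $p$.

**(A)** (Lewko [17]; Miao and Xie [18].) In the plane, $m$ points and $l$ lines have $O((ml)^{2/3}+m+l+ml/p)$ incidences. So there is $c_1>0$ such that if $k\ge2$ and $m\le c_1pk$, then $O(m^2/k^3+m/k)$ lines contain at least $k$ of the points. The dual statement also holds.

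**(B)** (Rudnev [21].) In 3-space, $m=O(p^2)$ points with no $k$ on a line have $O(l\sqrt m+kl)$ incidences with $l\ge m$ planes.

**(C)** (de Zeeuw [23, Lemma 3.1], after [10, 16].) Take two sets of at most $m=O(p^2)$ lines in 3-space, such that no quadric contains $s$ lines from each. Then $O(m^{3/2}+sm)$ points lie on a line from each set.

**(D)** (Ellenberg, Solymosi and Zahl [6].) Take $m\le cp^2$ irreducible plane curves of degree at most 2, where $c$ is a small constant. There are $O(m^{3/2})$ pairs consisting of one of the curves and a point where it is tangent to another.

In this section and the next, $H$ is a subset of $G$ of size $n$, with at most $K$ points on a line and at most $Q$ in a plane. We call $H$ *spread* if $p\lesssim n\le p^2$ and $Q^2\lesssim pn$. The proof of the first lemma adapts Wolff's hairbrush argument [22].

**Lemma 4.1.** *If $H$ is spread and $k\ge2$, then the number $l$ of lines containing between $k$ and $2k$ points of $H$ is $\lesssim n^2/k^3+n/k$.*

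**Proof.** We may assume that $k$ exceeds a large constant. Write $h_\Pi=|H\cap\Pi|$ for a plane $\Pi$.

Suppose first that $Q>c_1pk$, so that $k^2\lesssim n/p$. At least half of the $p+1$ planes through any one of our lines have $h_\Pi\le4k+2p\le c_1pk$. Applying (A) in these planes gives
$$pl\lesssim\sum_\Pi(h_\Pi^2/k^3+h_\Pi/k)\lesssim pn^2/k^3+p^2n/k\lesssim pn^2/k^3.$$

Now suppose that $Q\le c_1pk$. A *fork* is an ordered pair of distinct lines of the family that meet in $H$. We may assume that $lk\ge2n$, so there are at least $(lk)^2/2n$ forks.

Consider a plane containing $\lambda\ge2$ of the lines, and put $D=h_\Pi/k$. We claim that it contains $O(\lambda D)$ forks. If $D\le k$, then $\lambda=O(D)$ by (A), and the claim is clear. If $D>k$, then $\lambda=O(D^2/k)$. Let $j_0$ be a large constant multiple of $D/k$. Points on at most $j_0$ of the lines account for $O(j_0k\lambda)$ forks. No point is on more than $2D$ of them, and for $j>j_0$ the dual of (A) shows that $O(\lambda^2/j^3+\lambda/j)$ points are on about $j$. These account for $O(\lambda^2/j_0+\lambda D)$ forks, which proves the claim.

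Such a plane has at least $k-1$ points of $H$ off any one of its lines. So the sum of $D$ over these planes through a fixed line is $O(n/k)$, and there are $O(ln/k)$ forks in all. Hence $l=O(n^2/k^3)$. $\square$

In particular, for $k\le\sqrt n$ the number of pairs of points on lines with about $k$ points is $\lesssim n^2/k$. The number of pairs on lines with more than $\sqrt n$ points is $\lesssim nK$.

Call a random pair $(a,b)\in H^2$ *admissible* if $a$ and $b$ are independent and identically distributed conditionally on some auxiliary variable, each value of $a$ has probability $O(1/n)$, and each value of $(a,b)$ with $a\ne b$ has probability $O(1/n^2)$. An independent uniform pair is admissible.

**Lemma 4.2.** *Let $H$ be spread, let $(a,b)$ be admissible, and let $\phi,\phi'$ be functions on $G$ with $0\le\phi,\phi'\lesssim1$. For each class $C\ne\{1\}$ put $m_C=\sum_C\phi^2$, $m'_C=\sum_C\phi'^2$ and $\varepsilon_C=\mathbb P(ab^{-1}\in C)$.*

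*(i) If $c$ is independent of $(a,b)$ and distributed like $a$, then*
$$\mathbb E\phi(c^{-1}ab^{-1}c)\lesssim\mathbb P(a=b)+K/n+\Big(n^{-1}\sum_C\varepsilon_Cm_C\Big)^{1/2}.$$

*(ii) Let $\mathcal S$ be a set of pairs of distinct points, each spanning a line with at most $2k$ points of $H$, and let $e_C$ of them have $ab^{-1}\in C$. Then*
$$\mathbb E\,1_{\mathcal S}(a,b)\phi(b^{-1}a)\phi'(ab^{-1})\lesssim n^{-2}\sum_C(ke_Cm_Cm'_C)^{1/2}.$$

**Proof.** For a line subgroup $L$, let $s(L)$ count the pairs $a\ne b$ in $H$ with $ab^{-1}\in L$. Discard $L$ if more than half of these pairs are on lines with more than $\sqrt n$ points. This discards an event of probability $\lesssim K/n$.

For the remaining $L$, Cauchy–Schwarz and Lemma 4.1 give
$$\sum_Ls(L)^2\le4n\sum_{\ell:\ 2\le|H\cap\ell|\le\sqrt n}|H\cap\ell|^3\lesssim n^3.$$
For fixed $h\in L\setminus\{1\}$, the law of $c^{-1}hc$ has squared $\ell^2$ norm $O((n+s(L))/n^2)$. The average of this over the remaining $h=ab^{-1}$ is $\lesssim1/n$. Two applications of Cauchy–Schwarz now give (i).

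For (ii), the values of $b^{-1}a$ and $ab^{-1}$ are conjugate, and they confine $b$ to a coset of the centralizer. So each pair of values arises from $O(k)$ pairs in $\mathcal S$. Apply Cauchy–Schwarz in each class. $\square$

**Lemma 4.3.** *Let $H$ be spread, with $p\le n\le c_0p^2$ for a small constant $c_0$.*

*(i) There are an admissible pair with $\mathbb P(a=b)=O(p/n)$ and planes $\Pi_a$, $a\in H$, with the following property. For each class $C\neq\{1\}$, the pair takes $O(n^{3/2})$ values with $ab^{-1}\in C$, $b\notin\Pi_a$ and $a\notin\Pi_b$.*

*(ii) There is $H'\subset H$ of size at least $n/2$ in which $ab^{-1}=cd^{-1}$ has $\lesssim n^{5/2}p^{1/2}$ solutions.*

**Proof.** A *flag* is a pair $(a,x)\in H\times\mathbb P^1$, and its coset is $\{g:gx=ax\}$. Call it *good* if

- $aU_x$ contains no other point of $H$;
- its coset contains $O(n/p)$ points of $H$;
- each line through $a$ in its coset contains $\lesssim\sqrt{n/p}$ points of $H$.

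With suitable implied factors, 99 percent of flags are good. For the first condition, apply (D) to the graphs of the Möbius maps. For the second, note that distinct maps agree at no more than two points. For the third, use Lemma 4.1 and the fact that a line lies in at most two Borel cosets.

(i) Discard the cosets that have fewer than $n/10p$ good flags. Choose a remaining good flag $(a,x)$ uniformly, and then a good flag $(b,x)$ with the same coset. This pair is admissible, and $\mathbb P(a=b)=O(p/n)$.

Remove from $H$ disjoint collinear sets of size more than $\sqrt n$ for as long as possible, and let $H_0$ be what is left. On the line of a removed set, the map $a\mapsto\mathrm{tr}(ab^{-1})^2/\det(ab^{-1})$ is constant or at most two-to-one. It is constant only if $b$ lies in a certain plane depending on the line, which we take as $\Pi_a$. (For $a\in H_0$, take any plane.) So the pairs not contained in $H_0$ contribute $O(n^{3/2})$.

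For pairs in $H_0$, lift each element to a matrix of determinant 1 over $\overline{\mathbb F}_p$. The eigenvalue $\lambda$ of $b^{-1}a$ at $x$ is determined by $C$ up to $O(1)$ choices, and $\lambda^2\ne1$. Fix $\lambda$, and regard the graphs of the linear maps $a$ and $\lambda b$ as two families of lines in $\mathbb P^3$. Two such lines meet exactly when $\mathrm{tr}(a\bar b)=\lambda+\lambda^{-1}$. Each of our pairs gives an intersection point above $x$, and this point determines the pair because the flags are good. By (C), it remains to show that no quadric contains $10\sqrt n$ lines from each family.

If some lines of one family meet pairwise, then the differences of their matrices span a totally isotropic subspace of a non-degenerate 3-dimensional space, so the matrices are collinear. This disposes of cones and pairs of planes.

On a smooth quadric, each family would have $5\sqrt n$ lines in a single ruling. These rulings are different: the lines of the first family are isotropic for a symplectic form for which those of the second are not, and a ruling with three isotropic lines consists of isotropic lines. So $\mathrm{tr}(a\bar b)$ would be constant on a product of two non-collinear sets. This is impossible, because a non-degenerate form in four dimensions has rank at least 2 on a pair of 3-dimensional subspaces.

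(ii) Here we follow the affine energy argument of [20]. Let $H'$ consist of the points for which at least $7/8$ of the flags are good. Given a solution in $H'$ and a point $x$, put $y=bx$, $x'=d^{-1}y$ and $y'=ax=cx'$. For at least half of all $x$, the flags $(a,x),(b,x),(c,x'),(d,x')$ are all good.

Fix $x,x',y,y'$ and move each of them to $\infty$. Then the four maps become affine maps $z\mapsto\alpha z+\beta$, and the equation becomes
$$\alpha_a\alpha_d=\alpha_b\alpha_c=:\gamma,\qquad\gamma(\beta_a-\beta_c)=\alpha_a\alpha_c(\beta_b-\beta_d).$$
For fixed $\gamma$, this is an incidence between the point $(\alpha_a,\beta_a,\alpha_a\beta_d)$ and a plane that determines $(b,c)$. By goodness, $\alpha_a$ determines $(a,d)$, there are $O(n/p)$ points, and $\lesssim\sqrt{n/p}$ of them lie on any line.

By (B), adding planes if necessary, the number of incidences is $\lesssim\sqrt{n/p}$ times the number of points and planes. Summed over $x,x',y,y'$ and $\gamma$, the latter number is $O(p^2n^2)$. Each solution has been counted at least $p/2$ times, so the result follows. $\square$

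## §5. Level sets of matrix coefficients.

Suppose that $\xi,\eta$ have norm $\lesssim1$ and that $\langle h\xi,\eta\rangle\gtrsim t$ for all $h\in H$. Let $(a,b)$ be admissible, let $c$ be as in Lemma 4.2, and let $\mu$ be the mean of the operator $a$. Conditional independence and convexity give
$$\mathbb Ef_\xi(c^{-1}ab^{-1}c)=\mathbb E\langle b^{-1}c\xi,a^{-1}c\xi\rangle\ge\|\mu^T\mu\xi\|^2\gtrsim t^4,\tag{5}$$
$$\mathbb Ef_\xi(b^{-1}a)f_\eta(ab^{-1})\ge\|\mathbb E\,a\xi\otimes a^{-1}\eta\|^2\gtrsim t^4.\tag{6}$$
For the last step of (6), take the inner product with $\eta\otimes\xi$. We shall compare these lower bounds with Lemma 4.2.

**Lemma 5.1.** *Let $\xi$ have norm $\lesssim1$ and lie in a non-linear representation. If $t\ge p^{-1/9}$ and $|\xi|_x^2\le t/2$ for all $x$, then $|\{|f_\xi|\ge t\}|\lesssim pt^{-8}$.*

**Proof.** Take a subset $H$ on which $f_\xi$ has constant sign, with $pt^{-4}\le n\le p^2$. (If there is none, we are done.) By Lemma 2.1 it is spread, and $m_C\lesssim p$ for $\phi=|f_\xi|$. So (5) and Lemma 4.2(i), for an independent pair, give $t^4\lesssim(p/n)^{1/2}$. Since $pt^{-8}\ll p^2$, the lemma follows. $\square$

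**Corollary 5.2.** *If $z$ has norm $O(1)$, lies in a non-linear irreducible representation and satisfies $|z|_x^2=O(p^{-3/10})$ for all $x$, then $\mathbb Ef_z^4\lesssim p^{-8/5}$.*

**Proof.** By (2) we may assume that $N=N(z)\ge p^{2/5}$, and then $\sum f_z^4\lesssim pN$. By Lemma 3.1 there is a level $t$ such that the number $n$ of elements with $|f_z|\ge t$ satisfies $nt^6\gtrsim N^3$. Hence $t^2\gtrsim N^2/p\ge p^{-1/5}$. Lemma 5.1 now gives $N^3\lesssim pt^{-2}\lesssim p^2/N^2$, so $N\lesssim p^{2/5}$. $\square$

Lemma 5.1 has the exponent 8, and we need to get below 6. This is possible for coefficients that involve many different representations.

**Proposition 5.3.** *Let $\xi=\bigoplus\sqrt{c_\pi}z_\pi$ and $\eta=\bigoplus\sqrt{c_\pi}y_\pi$, where the sums are over distinct non-linear irreducibles, $z_\pi$ and $y_\pi$ have norm $O(1)$, $\sum c_\pi\lesssim1$ and $\sum c_\pi^2\lesssim p^{-1/3}$. Let $t\ll1$. Then there is no set $H$ with $n\gtrsim pt^{-6}$ and $Q\lesssim pt^{-2}$ on which $\langle h\xi,\eta\rangle\gtrsim t$.*

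**Proof.** Suppose that there is one. Orthogonality gives $nt^2\lesssim p^{5/3}$, so we may assume that $t\approx p^{-\tau}$ with $0<\tau\le1/6$. Shrink $H$ so that $n\approx pt^{-6}$ and $n\le c_0p^2$. It is then spread.

*Flattening.* Apply Lemma 3.2 with $\sigma=3/10$ to each $z_\pi$ and $y_\pi$. If $z^\sharp$ is one of the resulting parts and $y$ has norm $O(1)$, then $|\langle hz^\sharp,y\rangle|\le\sum_x\phi_x$, where $\phi_x=m_xm'_{hx}$. Here $m$ and $m'$ are non-negative, have $\ell^2$ norm $O(1)$, and $\|m\|_1=O(p^{3/20})$.

Deleting the entries of $m'$ below $tp^{-4/25}$ changes the sum by $\ll t$, and leaves $\|m'\|_1=O(p^{4/25}/t)$. Now
$$\sum\phi_x=O\Big(\big(\sum_{x,x',x''\text{ distinct}}\phi_x\phi_{x'}\phi_{x''}\big)^{1/3}+\big(\sum\phi_x^2\big)^{1/2}\Big).$$
Three values determine $h$, so the mean of this over $H$ is
$$O\big(\|m\|_1\|m'\|_1n^{-1/3}+(Q/n)^{1/2}\big)\ll t.$$
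The same argument applies to $y^\sharp$, using $H^{-1}$. After discarding at most half of $H$, we may therefore assume that $|z_\pi|_x^2$ and $|y_\pi|_x^2$ are $O(p^{-3/10})$.

*Sums over classes.* We have $\sum_gf_\xi^2\lesssim p^{5/3}$. For an irreducible $\rho$, let $X_\rho$ be the squared norm of the $\rho$-isotypic part of $\xi\otimes\xi$. Then
$$m_C:=\sum_Cf_\xi^2=|C|\sum_\rho X_\rho\chi_\rho(C)/d_\rho.$$
The linear $\rho$ contribute at most $2|C|\,\mathbb Ef_\xi^2\lesssim p^{2/3}$.

Multiplicities are bounded, so the corresponding numbers for $z_\pi\otimes z_{\pi'}$ have sum of squares $O(p\,\mathbb Ef_{z_\pi}^2f_{z_{\pi'}}^2)$. By Corollary 5.2 this is $\lesssim p^{-3/5}$. Hence $\sum X_\rho^2\lesssim p^{-3/5}$ by the triangle inequality. Orthogonality of characters now gives
$$m_C\lesssim p^{2/3}+r_C,\quad\text{where }\|r\|_2\lesssim p^{6/5}.\tag{7}$$
In particular $\|m\|_2\lesssim p^{6/5}$. The same estimates hold for $\eta$.

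*The case $\tau<1/10$.* Use the pair from Lemma 4.3(i). Apart from a part of total mass $O(Q/n)$, each $\varepsilon_C$ is $O(n^{-1/2})$. Also $p/n\ll t^4$. So (5), (7) and Lemmas 4.2(i) and 2.1(i) give
$$nt^8\lesssim p^{2/3}+p^{6/5}n^{-1/4}+pQ/n.$$
The exponent of $p$ on the left is $1-2\tau$. Those on the right are at most $2/3$, $19/20-3\tau/2$ and $1-4\tau$, and all three are smaller.

*The case $\tau>1/10$.* Use an independent pair, and sort the pairs dyadically by the number $k$ of points on their line. Those with $k>\sqrt n$ have probability $\lesssim p/n$. For the others $\sum_Cke_C\lesssim n^2$. So (6), (7) and Lemma 4.2(ii) give
$$nt^4\lesssim p^{6/5}.\tag{8}$$
This says that $1+2\tau\le6/5$, a contradiction.

*The case $\tau=1/10$.* Here $n\approx p^{8/5}$, and we must improve (8) slightly.

We first bound the size $n'$ of the set $\{|f_\xi|\ge t'\}$ for $t'\gtrsim p^{-1/5}$. By Lemma 2.1, its subsets of size between $pt'^{-4}$ and $c_0p^2$ are spread. Take such a subset, of size $n''$, on which $f_\xi$ has constant sign. The proof of (8) gives $n''t'^4\lesssim p^{6/5}$.

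If $a,b$ are independent and uniform in the subset supplied by Lemma 4.3(ii), then Cauchy–Schwarz gives
$$t'^2\lesssim\mathbb Ef_\xi(ab^{-1})\lesssim(n''^{-3/2}p^{1/2}\cdot p^{5/3})^{1/2}.$$
Hence $n''\lesssim p^{89/45}\ll p^2$. It follows that $n'\lesssim\min(p^{6/5}t'^{-4},p^{89/45})$. Take the geometric mean of these bounds with weights $3/4$ and $1/4$, and sum dyadically. For every $k\ge1$ we get
$$\sum_{g:\ |f_\xi(g)|\gtrsim t^2\sqrt k}f_\xi(g)^2\lesssim p^{8/5-1/180}k^{-1/2}.\tag{9}$$
The same holds for $\eta$.

Now apply (6) to the pair from Lemma 4.3(i). Pairs with $a=b$ or with $k>\sqrt n$ contribute $\lesssim p/n$. If $a$ is fixed and $b$ ranges over a plane, then so do $b^{-1}a$ and $ab^{-1}$. So by Lemma 2.1 the pairs with $b\in\Pi_a$ or $a\in\Pi_b$ contribute $\lesssim p/n+p^{-3/10}Q/n$. All these contributions are $\ll t^4$.

Hence for some dyadic $k\le\sqrt n$ the remaining pairs contribute $\gtrsim t^4$. They have probability $\lesssim1/k$. We may therefore restrict to those for which one of the two factors, say $f_\xi$, has modulus $\gtrsim t^2\sqrt k$.

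Put $q_C=ke_C/n^2$. Then $\sum q_C\lesssim1$ and $q_C\lesssim kp^{-4/5}$. Let $\phi$ be the truncation of $|f_\xi|$ just described, and let $\phi'=|f_\eta|$. Lemma 4.2(ii), together with (7) and (9), gives
$$\begin{aligned}p^{6/5}\approx nt^4&\lesssim\Big(\sum_g\phi^2\Big)^{1/2}\|m'\|_2^{1/2}\|q\|_2^{1/2}\\&\lesssim(p^{8/5-1/180}k^{-1/2})^{1/2}\,p^{3/5}\,(kp^{-4/5})^{1/4}=p^{6/5-1/360}.\end{aligned}$$
This is again a contradiction. $\square$

## §6. Sets that are not concentrated on Borel cosets.

**Proof of Theorem 1.2.** Put $r=p^{1/3}$. For a set $A$, let $\kappa$ be the largest proportion of $A$ in a Borel coset, and let $s_\pi=\|\pi(\mu_A)\|$.

If the theorem is false, then along some sequence there are a set $A$ with $|A|\gtrsim r^8$ and $\kappa\ll r^{-2}$, and a non-linear irreducible $(\rho,V)$ with $s_\rho\gtrsim1/r$. Plancherel's identity gives $\sum s_\pi^2=O(p^2/|A|)$, the sum being over non-linear $\pi$. Hence $|A|\approx r^8$.

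By (1), for $u,v\in V$ of norm $O(1)$ and $h\in G$,
$$\mathbb E_{a\in A}\langle ahu,v\rangle^2=\sum_{\pi\text{ generic}}\langle hP_\pi(u\otimes u),\pi(\mu_A)^TP_\pi(v\otimes v)\rangle+O(\kappa).\tag{10}$$
By Cauchy–Schwarz,
$$\mathbb E_{a\in A}\langle au,v\rangle^2\lesssim\kappa+r^{-5/2}(N(u)N(v))^{1/4}.\tag{11}$$

*Passing to a subset.* Let $u,v$ be top singular vectors of $\rho(\mu_A)$, and apply Lemma 3.2 with $\sigma=3/8$. Then $N(u^\sharp)$ and $N(v^\sharp)$ are $O(p^{1/8})$. By (4) and (11), the terms involving $u^\sharp$ or $v^\sharp$ contribute $\ll1/r$ to $\mathbb E\langle au,v\rangle$.

So the set $A'=\{a\in A:\langle au^\flat,v^\flat\rangle\ge s_\rho/4\}$ satisfies $\|\sum_{A'}\rho(a)\|\ge2s|A|$ for some $s\approx1/r$. By Lemma 2.1 it has $\lesssim pr^2$ elements in each Borel coset.

Choose $A''\subset A'$ to maximize $\|\sum_{A''}\rho(a)\|-s|A''|$. The maximum is at least $s|A|$, so $|A''|\approx r^8$ by Plancherel's identity. From now on we write $A$ for $A''$, and $u,v$ for its top unit singular vectors. Then $\kappa\lesssim1/p$. Comparing $A$ with $A\setminus\{a\}$ shows that
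$$\langle au,v\rangle\ge s\qquad\text{for every }a\in A.\tag{12}$$

Since $s_\rho u=\mathbb E_aa^{-1}v$, we have $|u|_x\lesssim r\,\mathbb E_a|v|_{ax}\lesssim r\sqrt\kappa$. So $|u|_x^2\lesssim p^{-1/3}$, and likewise for $v$. Replacing $A$ by $A^{-1}$ if necessary, we may assume that $N(u)\ge N(v)$. Write $N(u)=r\omega^2$. Then $\omega\gtrsim1$ by (11).

*Overlaps with translates.* Let $F(h)=\mathbb P_{a\in A}(ah\in A)$. Its Fourier expansion is
$$F(h)=\frac{|A|}{|G|}\sum_\pi d_\pi\,\mathrm{tr}\big(\pi(\mu_A)^T\pi(\mu_A)\pi(h)\big).$$
The linear terms are $\lesssim1/r$. The rest is $f_\zeta$, where $\zeta$ is the non-linear part of $1_A/\sqrt{|A|}$ in the right regular representation.

The expansion shows that $f_\zeta-\lambda f_u$ is positive definite for some $\lambda\approx1$. Products of positive definite functions have non-negative sums, so Lemma 3.1 gives
$$\sum f_\zeta^6\gtrsim\sum f_u^6\gtrsim p\omega^6.$$
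Choose $T$ such that $H=\{|f_\zeta|\ge T\}$ has size $n\gtrsim p\omega^6T^{-6}$. Since $\sum f_\zeta^2=O(p^2)$, we have $T\gtrsim p^{-1/4}\gg1/r$. Hence $F\approx f_\zeta\ge T$ on $H$. Put $t=T/\omega$, so that $n\gtrsim pt^{-6}$.

By (12), $1_A(g)\lesssim r^2\langle gu,v\rangle^2$. So by Lemma 3.3, the projection of $1_A/\sqrt{|A|}$ onto the vectors fixed by a line subgroup has squared norm $\lesssim p^{-1/12}$, and $\lesssim1/r$ if the subgroup is unipotent. This has two consequences. First, $|\zeta|_x^2\lesssim1/r$, so $Q\lesssim pT^{-2}\lesssim pt^{-2}$ by Lemma 2.1. Secondly, the sum of $F$ over any line is $\lesssim p^{11/12}$.

*The case $t\ll1$.* By (12), $F(h)\lesssim r^2\mathbb E_a\langle ahu,v\rangle^2$. Put
$$c_\pi=r^2\omega^{-1}s_\pi(w_\pi(u)w_\pi(v))^{1/2}.$$
Then (10) shows that $\langle h\xi,\eta\rangle\gtrsim t$ on $H$, for vectors $\xi,\eta$ of the form in Proposition 5.3. By Cauchy–Schwarz and (4),
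$$\sum c_\pi\lesssim r\omega^{-1}(N(u)/p)^{1/2}=1,\qquad\sum c_\pi^2\lesssim r^4p^{-1}\sum s_\pi^2\lesssim p^{-1/3}.$$
This contradicts that proposition.

*The case $t\approx1$.* Now $T\approx1$, and $n\approx p$ by Lemma 5.1. The set $H$ is spread, and $K\lesssim p^{11/12}$. Take an independent pair, and let $\phi=|f_\zeta|1_{|f_\zeta|\ge t'}$, with $t'\approx1$ small enough that (5) still holds with $\phi$ in place of $f_\zeta$.

By Lemma 5.1, $\sum\phi^2\lesssim p$. So Lemma 4.2(i) shows that some class has $\varepsilon_C\gtrsim1$. After lifting to determinant 1, this means that $\mathrm{tr}(a\bar b)$ takes a single value on $\gtrsim n^2$ pairs.

By Hölder's inequality there are then $\gtrsim n^6$ sextuples $(a_1,a_2,a_3,b_1,b_2,b_3)$ with all the $\mathrm{tr}(a_i\bar b_j)$ equal. As we saw in the proof of Lemma 4.3, in each of them the $a_i$ or the $b_j$ are collinear. So there are only $O(n^5K)\ll n^6$ of them. This contradiction completes the proof. $\square$

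## §7. Solving the equation.

**Proof of Theorem 1.1.** Take $\beta=1/100$, let $\epsilon$ be given by Theorem 1.2, and let $\delta=\min(\epsilon/2,1/1000)$. Replacing $C$ by $C^{-1}$, we must solve $abc=1$. We may assume that all three sets have size $\lceil p^{8/3-\delta}\rceil$.

For probability measures $\mu_1,\mu_2,\mu_3$ on $\mathrm{PSL}_2(p)$, put
$$\Lambda(\mu_1,\mu_2,\mu_3)=|G|\,\mu_1*\mu_2*\mu_3(1)=2+\sum_{\rho\text{ non-linear}}d_\rho\,\mathrm{tr}\big(\rho(\mu_1)\rho(\mu_2)\rho(\mu_3)\big).$$
As in [9], the sum has modulus at most $|G|\,\|\mu_2\|_2\|\mu_3\|_2\max_\rho\|\rho(\mu_1)\|$, and similarly with the roles permuted.

From each set, repeatedly remove its intersection with a Borel coset whenever this has more than $p^{2-\beta}$ elements. Call the removed sets *pieces*. If at least half of one of the sets survives, then Theorem 1.2 applies to what survives. The sum above is then $O(p^{\delta-\epsilon})$, and we are done.

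So we may replace each set by the union of its pieces. There are $O(p^{2/3+\beta})$ pieces, in distinct cosets, and each has measure $O(\kappa)$, where now $\kappa=p^{-2/3+\delta}$. A piece in $\{g:gx=y\}$ has *source* $x$ and *target* $y$.

If one source or one target accounts for a tenth of a set, keep only the corresponding pieces. After this, in each set, either no source and no target has measure more than $1/10$, or one of the two is constant and each value of the other has measure $O(\kappa)$.

*Smoothing.* Define $\tilde\mu_A$ by averaging each piece on the right over $U_x$, where $x$ is its source. By the proof of Lemma 2.1(ii), $\|\rho(\mu_A-\tilde\mu_A)\|\lesssim p^{(\beta-1)/2}$. Distinct Borel cosets share $O(p)$ elements, so $\|\tilde\mu_A\|_2^2=O(p^\beta/|A|)$. Do the same for $B$ and $C$. This changes $\Lambda$ by $\lesssim p^{-1/6+3\beta/2+\delta}=o(1)$, so it is enough to bound the smoothed $\Lambda$ away from zero.

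The smoothed measures are mixtures of uniform measures on unipotent cosets. Lift these to $\mathrm{SL}_2(p)$, where they become the sets $\{av_1=w_1\}$, $\{bv_2=w_2\}$ and $\{cv_3=w_3\}$ for three independent random pairs of non-zero vectors. Write $[\cdot,\cdot]$ for the determinant. If $[w_3,v_2]$ and $[v_3,w_1]$ are non-zero, then the solutions of $abc=1$ correspond to the vectors $z=bw_3=a^{-1}v_3$ such that
$$[z,w_2]=[w_3,v_2],\qquad[z,v_1]=[v_3,w_1].$$
There is exactly one of these if also $[v_1,w_2]\ne0$.

Each of the three determinants vanishes either identically or with probability at most $1/10$. If none vanishes identically, then $\Lambda\ge7/10-o(1)$.

*The degenerate case.* Otherwise, by cyclic symmetry and scaling, we may assume that $v_1=w_2$ is a fixed vector. Then there are $p$ solutions whenever $[w_3,v_2]=[v_3,w_1]\ne0$. Thus
$$\Lambda\ge(1+o(1))\sum_\chi\mathbb E\,\chi([w_3,v_2])\bar\chi([v_3,w_1]),$$
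where $\chi$ runs over the characters of $\mathbb F_p^*$, extended by $\chi(0)=0$. The trivial character contributes $1-O(\kappa)$. We shall show that the others contribute $o(1)$.

Fix a representative vector for each point of $\mathbb P^1$, and write
$$A_\chi(x)=\mathbb E\chi([x,w_1])=\sum_y\alpha_\chi(y)\chi([x,y]).$$
Here $\alpha_\chi$ is supported on the $O(p^{2/3+\beta})$ targets of $A$. Each value of $w_1$ has probability $O(\kappa/p)$, so $\sum_\chi\|\alpha_\chi\|_2^2=O(\kappa)$. For $\chi\ne1$, orthogonality gives $\|A_\chi\|_2=\sqrt p\,\|\alpha_\chi\|_2$.

On a set $Z$ of size at most $p^{3/8}$ we can do better, by Karatsuba's familiar argument. If $\gamma$ is a unit vector supported on $Z$, then Weil's bound gives
$$\sum_y\Big|\sum_x\gamma(x)\chi([x,y])\Big|^4=O(p+\sqrt p\,|Z|^2).$$
By Hölder's inequality and duality,
$$\|A_\chi1_Z\|_2=O(p^{1/2-1/48+\beta/4}\|\alpha_\chi\|_2).$$
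The same estimates hold for $B_\chi(y)=\mathbb E\chi([y,v_2])$.

Let $M(x,y)$ be the measure of the piece of $C$ with source $x$ and target $y$. We must bound
$$\sum_{\chi\ne1}\sum_{x,y}M(x,y)|A_\chi(x)||B_\chi(y)|.$$
The matrix $M$ has Hilbert–Schmidt norm $O(\sqrt\kappa)$. At most $p^{3/8}$ rows and $p^{3/8}$ columns have sum greater than $p^{-3/8}$. If these are deleted, then what remains has operator norm at most $p^{-3/8}$. So the total is
$$O\big(p\kappa\,(p^{-3/8}+\sqrt\kappa\,p^{-1/48+\beta/4})\big)=o(1).$$
This completes the proof. $\square$

## §8. Open questions.

The exponent for $\mathrm{PSL}_2(p)$ is now known to be at least $5/6$ and strictly less than $8/9$. The main question remains open.

**Question 8.1.** *Does every product-free subset of $\mathrm{PSL}_2(p)$ have size at most $p^{5/2+o(1)}$?*

Much of the work in Section 5 is needed because we cannot improve the bound $w_\pi=O(p^{-1/2})$ in (4). A positive answer to the next question would replace that work and give a respectable value of $\delta$.

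**Question 8.2.** *Is $N(u)\le p^{o(1)}$ for every unit vector $u$ in a non-linear irreducible representation of $\mathrm{PGL}_2(p)$?*
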